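\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,amscd}
\usepackage[hmargin=1.25in,vmargin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}{Claim}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem*{assumption}{Assumption}
\newtheorem*{definition}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem*{example}{Example}

\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\HH}{H}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\CH}{\widetilde{\HH}}
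\newcommand{\CC}{\widetilde{C}}
\newcommand{\tor}{\mathrm{tor}}
\newcommand{\fr}{\mathrm{fr}}
\newcommand{\ext}{{\textstyle\bigwedge}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}

\title{The integral homology of congruence subgroups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We calculate the integral homology groups of the congruence subgroups $\SL_n(\Z,q)$ for
large $n$. In each degree, the calculation covers all but finitely many prime powers
$q=p^m$. The $p$-torsion has cyclic summands of orders roughly $q,q^3,q^7,q^{11},\ldots$,
and further summands whose orders are governed by values of the $p$-adic zeta function.
Previous work counted these summands in degrees less than $p-1$, but did not give their
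orders. The main tool is a general theorem on $p$-adic analytic towers, which says that
integral homology stabilizes as a function of the level and can be read off from a
rational spectral sequence.
\end{abstract}

\section{Introduction}
\label{section:introduction}

\paragraph{Congruence subgroups.}
Let $q=p^m$ be a prime power and let $\SL_n(\Z,q)$ be the group of matrices in $\SL_n(\Z)$
that are congruent to the identity modulo $q$. Fix $k$ and take $n$ large. The abelian
group $\HH_k(\SL_n(\Z,q);\Z)$ is finitely generated, and Borel \cite{Borel} found its
rank. After inverting $p$ it is independent of $n$ and $m$ and is determined by algebraic
K-theory; see Charney \cite{Charney} and Randal-Williams \cite{RandalWilliams}. This
leaves the $p$-torsion, so the problem is to calculate $\HH_k(\SL_n(\Z,q);\Z_p)$.

\paragraph{Representation stability.}
Lee and Szczarba \cite{LeeSzczarba} showed that the answer for $k=1$ is $(\Z/q)^{n^2-1}$.
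Putman \cite{Putman} pointed out that the answer was already unknown for $k=2$, and
introduced central stability to describe how these groups vary with $n$. His theorem has
since been extended to integer coefficients and to a linear range
\cite{CEFN,ChurchEllenberg,CMNR,GanLi}, and Djament \cite{Djament} found the part of
$\HH_k$ that grows fastest with $n$. These results explain how the homology for large $n$
is assembled from the homology for small $n$, but they do not identify the groups.

\paragraph{Homology mod $p$.}
Calegari and Emerton \cite{CalegariEmerton} proved that the {\em completed homology}
$$\CH_i=\varprojlim_m \HH_i(\SL_n(\Z,p^m);\Z_p)$$
is independent of $n$ for large $n$ and is finitely generated over $\Z_p$. Calegari
\cite{Calegari} identified it with the homology of the fiber of
$B\SL(\Z)^+\rightarrow B\SL(\Z_p)^+$. He used this to study congruence subgroups in low
degrees, and in particular calculated $\HH_2(\SL_n(\Z,p);\F_p)$. Randal-Williams
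\cite{RandalWilliams} then calculated $\HH^k(\SL_n(\Z,q);\F_p)$ for $k<p-1$. His answer,
which does not depend on $m$, tells us how many cyclic summands the integral homology has.
It does not give their orders.

In this paper we find the groups themselves. Throughout, $n\gg0$ means that $n$ exceeds a
bound depending only on $k$ and $p$.

\paragraph{Large primes.}
When $p$ is large compared to $k$, there is a closed formula for every $m$. For $r\geq2$
and $a\in\Z_p$, let $\cK_r(a)$ be the differential graded algebra
$$\cK_r(a)=\Z_p[y_{2r-2}]\otimes\ext(z_{2r-1}),\qquad dz_{2r-1}=a\,y_{2r-2},$$
where subscripts indicate degrees. If $a\neq0$, then its homology is $\Z_p$ in degree $0$
and $\Z_p/a$ in each positive degree divisible by $2r-2$. For odd $r$, let
$\zeta_p(r)=L_p(r,\chi^{1-r})$ be the value of the Kubota--Leopoldt zeta function, where
$\chi$ is the Teichm\"uller character. Set $c_r=q^{2r-1}/p^r$. With $r$ ranging over
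$2\leq r\leq k/2+1$, define
\begin{align*}
\cY&=\bigotimes_{r\text{ even}}\Z_p[y_{2r-2}]\ \otimes\ \bigotimes_{r\text{ odd}}\cK_r(\zeta_p(r)),\\
\cW&=\bigotimes_{r\text{ even}}\cK_r(c_r)\ \otimes\ \bigotimes_{r\text{ odd}}
\Big(\cK_r\big(\gcd(c_r,\zeta_p(r))\big)\otimes\ext(z'_{2r-1})\Big).
\end{align*}
Finally, let $h_j$ be the coefficient of $x^j$ in $\prod_{r\geq2}(1+x^{2r-1})$, and define
polynomials $\rho_j(n)$ by
$$\rho_0(n)=0\qquad\text{and}\qquad\rho_j(n)+\rho_{j-1}(n)=\binom{n^2-1}{j}-h_j.$$

\begin{maintheorem}
\label{maintheorem:large}
For each $k\geq1$ there is a constant $P_k$ with the following property. If $p\geq P_k$
and $n\gg0$, then for every power $q=p^m$ with $m\geq1$ we have
$$\HH_k(\SL_n(\Z,q);\Z_p)\ \cong\ \HH_k(\cW)\ \oplus\
\bigoplus_{j=1}^k\HH_{k-j}(\cY\otimes\Z/q)^{\rho_j(n)}.$$
\end{maintheorem}

\begin{example}
For large $p$ and $n$, the first four homology groups are
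\begin{align*}
\HH_1&\cong(\Z/q)^{\rho_1},&
\HH_2&\cong(\Z/q)^{\rho_2}\oplus\Z/(q^3/p^2),\\
\HH_3&\cong(\Z/q)^{\rho_3+\rho_1},&
\HH_4&\cong(\Z/q)^{\rho_4+\rho_2}\oplus\Z/(q^3/p^2)\oplus\Z_p/(q^5/p^3,\zeta_p(3)).
\end{align*}
Here $\rho_1=n^2-1$ and $\rho_2=(n^2-1)(n^2-4)/2$.
\end{example}

\paragraph{Arbitrary primes.}
Our second theorem holds at every prime and in every degree, provided that $m$ is large.
For a finitely generated $\Z_p$-module $V$, let $V_{\tor}$ be its torsion submodule and
let $V_{\fr}=V/V_{\tor}$. Let $\cR$ be the set of $r\geq2$ such that the map
$$K_{2r-1}(\Z)\otimes\Q_p\longrightarrow K_{2r-1}(\Z_p;\Z_p)\otimes\Q\cong\Q_p$$
is zero. It contains all even $r$. For odd $p$, an odd $r$ lies in $\cR$ exactly when
$\zeta_p(r)=0$, which is conjectured never to happen \cite{Soule,Calegari}. We do not
assume this conjecture. Define integers $\gamma_k$ and $\nu_{k,r}$ by
$$\sum_k\gamma_kx^k=\prod_{s\geq3\text{ odd}}(1+x^{2s-1}),\qquad
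\sum_k\nu_{k,r}x^k=\frac{x^{2r-2}}{1-x^{2r-2}}
\prod_{\substack{s\in\cR\\ s>r}}\frac{1+x^{2s-1}}{1-x^{2s-2}}\cdot\sum_k\gamma_kx^k.$$

\begin{maintheorem}
\label{maintheorem:deep}
Fix a prime $p$ and some $k\geq1$. There is an integer $m_0$ and, for each $r\in\cR$, a
list $\cB_{k,r}$ of $\nu_{k,r}$ integers, such that for $n\gg0$ and $m\geq m_0$ we have
\begin{align*}
\HH_k(\SL_n(\Z,p^m);\Z_p)\ \cong\ &\Z_p^{\gamma_k}\ \oplus\
\bigoplus_{i+j=k}\ext^j\fsl_n(\Z_p)\otimes(\CH_i)_{\tor}\\
&\oplus\ \bigoplus_{i+j=k}\HH_j(p^m\fsl_n(\Z_p);\Z_p)_{\tor}\otimes(\CH_i)_{\fr}
\ \oplus\ \bigoplus_{r\in\cR}\ \bigoplus_{b\in\cB_{k,r}}\Z/p^{(2r-1)m+b}.
\end{align*}
Neither $m_0$ nor the lists $\cB_{k,r}$ depend on $n$.
\end{maintheorem}

\noindent
The third term involves Lie algebra homology, and is a sum of cyclic groups of order
$p^{m+O(1)}$. The list $\cB_{k,r}$ records the elementary divisors of an explicit linear
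map, given in \S \ref{section:deep}. Together, Theorems \ref{maintheorem:large} and
\ref{maintheorem:deep} describe $\HH_k(\SL_n(\Z,q);\Z)$ for $n\gg0$ for all but finitely
many prime powers $q$.

\begin{remark}
Although $\HH_1$ is killed by $q$, Theorem \ref{maintheorem:deep} shows that for
$k\equiv2\pmod4$ the exponent of the torsion in $\HH_k$ is comparable to $q^{k+1}$ as $m$
grows. For odd $p$ and $k\equiv0\pmod4$, this happens if and only if $\zeta_p(k/2+1)=0$.
\end{remark}

\begin{remark}
In each degree we leave open finitely many levels $q$, all of them small powers of small
primes. We do not give numerical bounds for $P_k$ or $m_0$, and we do not treat levels
that are not prime powers. Our isomorphisms are isomorphisms of abelian groups, and we do
not claim that they are equivariant.
\end{remark}

\paragraph{Stability in the level.}
Theorem \ref{maintheorem:deep} comes from a machine that applies to any $p$-adic analytic
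tower of groups whose completed homology is finitely generated over $\Z_p$ with trivial
action. It says that the homology of the $m^{\text{th}}$ group is eventually the sum of a
fixed group and of groups $\Z/p^{am+b}$ for a fixed list of pairs $(a,b)$. The summands
with a given $a$ correspond to the differentials on page $a$ of a {\em rational} spectral
sequence. This resembles the theorem of Grandet and Jaulent \cite{GrandetJaulent} on class
groups in $\Z_p$-extensions.

The reason is that the homology is computed by a small chain complex whose differential is
a sum $d_0+d_1+\cdots$ with $d_s$ divisible by $p^{s(m-6)}$. For large $m$ these terms
have very different sizes, so they can be diagonalized one after another, and no extension
problems arise. For $m=1$ this separation of scales is missing. To prove Theorem
\ref{maintheorem:large} we replace it by finding the exact divisibility of the $p$-adic
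regulator classes.

\paragraph{Outline of paper.}
The machine is stated in \S \ref{section:machine}, and Theorem \ref{maintheorem:deep} is
deduced from it in \S \ref{section:deep}. We build the small chain complex in
\S \ref{section:complex} and use it to justify the machine in \S \ref{section:proof}.
Theorem \ref{maintheorem:large} is proven in \S \ref{section:large}. From now on, homology
and cohomology have coefficients in $\Z_p$ unless others are indicated, and for profinite
groups they are continuous.

\section{Description of the machine}
\label{section:machine}

Fix a prime $p$, an integer $k\geq1$, and some $v\in\{1,2\}$, with $v=2$ if $p=2$. The
inputs are as follows.
\begin{itemize}
\item A Lie algebra $L$ over $\Z_p$ that is free of finite rank $\delta$. For $m\geq v$,
the Campbell--Hausdorff series makes $p^mL$ into a uniform pro-$p$ group $G(m)$.
\item A group $\Gamma$ of type $\mathrm{FP}_{\infty}$ and a homomorphism
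$\Gamma\rightarrow G(v)$ with dense image. We write $\Gamma(m)$ for the preimage of $G(m)$
and set $\CH_i=\varprojlim_m\HH_i(\Gamma(m))$.
\end{itemize}

\begin{assumption}
For $i\leq k$, the $\Z_p$-module $\CH_i$ is finitely generated and $G(v)$ acts trivially
on it.
\end{assumption}

There is a spectral sequence $\HH_j(G(m);\CH_i)\Rightarrow\HH_{i+j}(\Gamma(m))$, whose
construction is recalled in \S \ref{section:complex}. Tensor it with $\Q$, and keep only
the terms with $i\leq k$ and $i+j\leq k+1$. Lazard's isomorphism
$\HH_*(G(m))\otimes\Q\cong\HH_*(L)\otimes\Q$ from \cite{Lazard} is compatible with the
inclusions between the $G(m)$, so the result does not depend on $m$. Denote it by
$(E^a_{ji},d^a)$. We give it a first page by setting
$$E^1_{ji}=\ext^jL\otimes\CH_i\otimes\Q,$$
with $d^1$ the Chevalley--Eilenberg differential of $L$.

\begin{definition}
Let $\cE^1\subset E^1$ be the lattice $\ext^*L\otimes(\CH_*)_{\fr}$. Inductively, let
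$\cE^{a+1}\subset E^{a+1}$ be the image of $\cE^a\cap\ker(d^a)$.
\end{definition}

\begin{definition}
Consider a linear map between finite-dimensional $\Q_p$-vector spaces equipped with
lattices. In suitable bases of the lattices its matrix is diagonal, with nonzero entries
$p^{b_1},\ldots,p^{b_t}$. The integers $b_1,\ldots,b_t$, which may be negative, are the
{\em exponents} of the map.
\end{definition}

\noindent
Let $\cB_a$ be the list of exponents of $d^a$, as a map from total degree $k+1$ to total
degree $k$, with respect to $\cE^a$. Let $\gamma$ be the dimension of $E^{\infty}$ in
total degree $k$. The following theorem is proven in \S \ref{section:proof}.

\begin{theorem}
\label{theorem:machine}
In the above situation, choose $\kappa\geq0$ such that $p^{\kappa}$ kills $(\CH_i)_{\tor}$
for $i\leq k$ and all exponents of all the $d^a$ are at most $\kappa$. There is some
$m_0$, depending only on $k$ and $\kappa$, such that for $m\geq m_0$ we have
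$$\HH_k(\Gamma(m))\ \cong\ \Z_p^{\gamma}\ \oplus\
\bigoplus_{i+j=k}\ext^jL\otimes(\CH_i)_{\tor}\ \oplus\
\bigoplus_{a=1}^{k+1}\ \bigoplus_{b\in\cB_a}\Z/p^{am+b}.$$
\end{theorem}

\begin{remark}
The assumption holds for the tower of $p$-power level congruence subgroups of
$\SL_n(\mathcal{O})$ for any number ring $\mathcal{O}$ and large $n$
\cite{CalegariEmerton,Calegari}. We evaluate the answer only for $\mathcal{O}=\Z$.
\end{remark}

\section{Deep congruence subgroups}
\label{section:deep}

In this section we deduce Theorem \ref{maintheorem:deep} from Theorem
\ref{theorem:machine}.

\paragraph{Setup.}
Take $L=\fsl_n(\Z_p)$ and $\Gamma=\SL_n(\Z,p^v)$. Then $G(m)$ is the level $p^m$ subgroup
of $\SL_n(\Z_p)$ and $\Gamma(m)=\SL_n(\Z,p^m)$. The group $\Gamma$ is arithmetic and hence
of type $\mathrm{FP}_{\infty}$, and it is dense in $G(v)$.

We replace all spaces by their $p$-profinite completions, so the classifying space of a
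profinite group is the inverse system of the classifying spaces of its finite quotients.
Homology means the inverse limit of homology with coefficients in $\Z/p^a$. Let $\cS(R)$
be the completion of $B\SL(R)^+$. The spaces $\cS(\Z)$ and $\cS(\Z_p)$ are infinite loop
spaces whose homotopy groups are finitely generated over $\Z_p$, and $\cS(\Z_p)$ is the
limit of the $\cS(\Z/p^m)$ by \cite{Panin}. We therefore have a commutative square
\begin{equation}
\label{eqn:square}
\begin{CD}
B\Gamma(m) @>>> \cS(\Z)\\
@VVV @VVV\\
BG(m) @>>> \cS(\Z_p).
\end{CD}
\end{equation}
The fiber on the left has homology $\CH_*$. Let $Y$ be the fiber on the right. The next
theorem verifies the assumption of \S \ref{section:machine}.

\begin{theorem}[{Calegari--Emerton \cite{CalegariEmerton}, Calegari \cite{Calegari}}]
\label{theorem:calegari}
For fixed $i$ and large $n$, the module $\CH_i$ is finitely generated over $\Z_p$, the
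group $\SL_n(\Z_p)$ acts trivially on it, and \eqref{eqn:square} induces an isomorphism
$\CH_i\cong\HH_i(Y)$.
\end{theorem}

\paragraph{The rational spectral sequence.}
The rational cohomology of $\fsl_n$ is the exterior algebra on the forms
$$\omega_r(X_1,\ldots,X_{2r-1})=\sum_{\sigma\in S_{2r-1}}(-1)^{|\sigma|}
\tr(X_{\sigma(1)}\cdots X_{\sigma(2r-1)})\qquad(2\leq r\leq n).$$
By Lazard's isomorphism and homological stability, the map
$\HH_j(G(m))\otimes\Q\rightarrow\HH_j(\cS(\Z_p))\otimes\Q$ is an isomorphism when $n$ is
large compared to $j$ (see \cite{Wagoner}). We may thus regard the $\omega_r$ as classes
on $\cS(\Z_p)$. They are additive under block sum, so they span the primitive classes. Let
$e_r\in K_{2r-1}(\Z_p;\Z_p)\otimes\Q$ satisfy $\omega_r(e_r)=1$, and let $\theta_r$ be its
boundary in $\pi_{2r-2}(Y)\otimes\Q$.

By Borel's theorem, $\pi_*(\cS(\Z))\otimes\Q$ has one generator in degree $2r-1$ for each
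odd $r\geq3$. Hence $\theta_r\neq0$ exactly when $r\in\cR$, and the rest of
$\pi_*(Y)\otimes\Q$ has one generator $\xi_r$ of degree $2r-1$ for each odd $r\in\cR$. The
rational homology spectral sequence of $Y\rightarrow\cS(\Z)\rightarrow\cS(\Z_p)$ is
multiplicative for the Pontryagin product, and $e_r$ transgresses to $\theta_r$. It
therefore has
\begin{equation}
\label{eqn:e2}
E^2=\ext(e_r: r\geq2)\otimes\Q_p[\theta_r:r\in\cR]\otimes\ext(\xi_r:r\in\cR\text{ odd}),
\end{equation}
and its only nonzero differentials are
\begin{equation}
\label{eqn:differential}
d^{2r-1}=\theta_r\,\frac{\partial}{\partial e_r}\qquad(r\in\cR).
\end{equation}
For $n\gg0$, the square \eqref{eqn:square} induces an isomorphism on rational $E^2$-terms
with $i\leq k+1$ and $j\leq k+2$. Thus \eqref{eqn:e2} and \eqref{eqn:differential} also
describe the spectral sequence of \S \ref{section:machine}.

\paragraph{The lattices.}
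To obtain bounds that do not depend on $n$, we use the following.

\begin{lemma}
\label{lemma:lie}
Fix $j$. The exponent of the torsion subgroup of $\HH_j(\fsl_n(\Z);\Z)$ is bounded
independently of $n$. For large $n$, the image of $\HH_j(\fsl_n(\Z);\Z)$ in
$\HH_j(\fsl_n(\Q);\Q)$ is a lattice that does not depend on $n$.
\end{lemma}
\begin{proof}
The modules $\ext^j\fsl_n(\Z)$ form an FI-submodule of the finitely generated FI-module
$\ext^j\mathfrak{gl}_n(\Z)$. Finitely generated FI-modules over $\Z$ are Noetherian
\cite{CEFN}, so both $\HH_j(\fsl_n(\Z);\Z)$ and its torsion submodule are finitely
generated FI-modules. This gives the first statement. The rational homology stabilizes and
$S_n$ acts trivially on it, so finite generation also gives the second.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem:deep}]
Take $v=2$. The groups $\CH_i$ do not depend on $n$ for $n\gg0$. By Lemma \ref{lemma:lie},
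the exponents of $d^1$ are bounded independently of $n$, and the lattice
$\cE^2=\HH_*(L)_{\fr}\otimes(\CH_*)_{\fr}$ does not depend on $n$. Hence neither do the
later lattices or the exponents of \eqref{eqn:differential}. We can therefore use a single
$\kappa$, and so a single $m_0$, in Theorem \ref{theorem:machine}.

The Chevalley--Eilenberg complex of $p^mL$ is that of $L$ with its differential multiplied
by $p^m$. The summands with $a=1$ thus make up the third term in Theorem
\ref{maintheorem:deep}. The remaining ones have $a=2r-1$ with $r\in\cR$, and we set
$\cB_{k,r}=\cB_{2r-1}$.

It remains to count. The page $E^{2r-1}$ is freely generated by the pairs $e_s,\theta_s$
with $s\in\cR$ and $s\geq r$, together with one class of degree $2s-1$ for each odd
$s\geq3$, namely $e_s$ if $s\notin\cR$ and $\xi_s$ if $s\in\cR$. The image of
\eqref{eqn:differential} is $\theta_r$ times the subalgebra on all generators except
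$e_r$. Its dimension in degree $k$ is $\nu_{k,r}$. Likewise, $E^{\infty}$ has dimension
$\gamma_k$ in degree $k$.
\end{proof}

\section{The small chain complex}
\label{section:complex}

We return to the general setting of \S \ref{section:machine}. Let
$\Lambda_m=\Z_p[[G(m)]]$.

\paragraph{Lazard's theory.}
We need three facts about the groups $G(m)$. The first is \cite[III.2.3 and V.2.2]{Lazard},
applied to the $p$-valuation whose value on $G(s)\setminus G(s+1)$ is $s$. The second is
\cite[Theorems 3.1.1 and 3.3.3]{HuberKingsNaumann}. For the third, see
\cite[V.2.2]{Lazard} and \cite{BrowderPakianathan}.

\begin{theorem}
\label{theorem:lazard}
Let $m\geq v$.
\begin{enumerate}
\item The ring $\Lambda_m$ has a decreasing multiplicative filtration $F^w$, with
$F^w=\Lambda_m$ for $w\leq0$. The maps
$\Z_p\rightarrow\Lambda_m\rightarrow\Lambda_v\rightarrow\Z_p$ preserve filtrations, where
$\Z_p$ is filtered $p$-adically. The module $\Z_p$ has a resolution by filtered free
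$\Lambda_m$-modules that is exact on every $F^w$, and whose $j^{\text{th}}$ term has
$\binom{\delta}{j}$ generators, all of filtration $jm$.
\item There is an isomorphism $\HH^*(G(m))\cong\HH^*(p^mL)$ that is compatible with
Lazard's rational isomorphism. In particular $\HH_*(G(m))\cong\HH_*(p^mL)$, and Lazard's
isomorphism identifies $\HH^j(G(m))_{\fr}$ with $p^{-mj}\HH^j(L)_{\fr}$ and
$\HH_j(G(m))_{\fr}$ with $p^{mj}\HH_j(L)_{\fr}$.
\item If $p$ is odd, then $\HH^*(G(1);\F_p)$ is naturally the algebra of alternating forms
on $L/pL$, and the Bockstein is the Chevalley--Eilenberg differential up to sign.
\end{enumerate}
\end{theorem}

\noindent
Tensoring the resolution in (1) with $\Z_p$ gives a complex $C(m)$ that computes
$\HH_*(G(m))$. We identify its $j^{\text{th}}$ term with $\ext^jL$.

\paragraph{Completed chains.}
Let $\CC$ be the result of applying $\Lambda_v\otimes_{\Z\Gamma}-$ to a resolution of $\Z$
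by finitely generated free $\Z\Gamma$-modules. Its homology is $\CH_*$. By Shapiro's
lemma, $\Z_p\otimes^{\mathbf{L}}_{\Lambda_m}\CC$ computes $\HH_*(\Gamma(m))$. Filtering
$\CC$ by its truncations $\tau_{\geq i}\CC$ gives the spectral sequence of
\S \ref{section:machine}, which is the Serre spectral sequence of
$B\Gamma(m)\rightarrow BG(m)$. Set $M=\tau_{\leq k}\CC$. Then
$$\HH_k(\Gamma(m))\cong\HH_k(\Z_p\otimes^{\mathbf{L}}_{\Lambda_m}M).$$
For $i\leq k$, let $N(i)$ be a minimal free resolution of $\CH_i$ over $\Z_p$, placed in
degrees $i$ and $i+1$. Set $N=\bigoplus_{i\leq k}N(i)$, with differential $\partial_N$. We
say that $\ext^jL\otimes N$ has {\em exterior degree} $j$.

\begin{proposition}
\label{proposition:complex}
For $m\geq v$, the complex $\Z_p\otimes^{\mathbf{L}}_{\Lambda_m}M$ is quasi-isomorphic to
a complex $X=\ext^*L\otimes N$ with differential $d=d_0+d_1+\cdots$, where $d_s$ lowers
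exterior degree by $s$ and $d_0=\pm1\otimes\partial_N$. The filtration by the
$\tau_{\geq i}M$ corresponds to the filtration of $X$ by the subcomplexes
$\bigoplus_{i'\geq i}\ext^*L\otimes N(i')$, and its graded pieces are the tensor product
complexes $C(m)\otimes N(i)$. Moreover, the following hold.
\begin{enumerate}
\item If $m\geq3v$, then $X$ can be chosen so that $d_s$ is divisible by $p^{s(m-3v)}$ for
all $s$.
\item If $v=1$ and $M\otimes^{\mathbf{L}}\F_p$ is quasi-isomorphic to a direct sum of
shifts of the trivial module $\F_p$, then $X$ can be chosen so that $d_s$ is divisible by
$p^m$ for all $s\geq1$.
\end{enumerate}
\end{proposition}

\noindent
We call the above filtration of $X$ the {\em Postnikov filtration}.

\begin{proof}
The idea is to give $M$ a filtration compatible with that of $\Lambda_v$. The generators
of the resolution over $\Lambda_m$ have much higher filtration than those over
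$\Lambda_v$, and the difference has to be made up by powers of $p$. We keep track of
filtrations using Rees modules.

\setcounter{step}{0}
\begin{step}
We set up the graded category.
\end{step}

\noindent
Let $R_m=\bigoplus_{w\in\Z}F^w\Lambda_m$ and $S=\bigoplus_{w\in\Z}p^{\max(w,0)}\Z_p$.
These are graded rings, and we call $w$ the {\em weight}. The ring $S$ is central in $R_m$
and is also an $R_m$-module via the augmentation. For a graded module $V$, let $|V|$ be
the direct limit of the $V_w$ as $w\rightarrow-\infty$, along multiplication by
$1\in F^{-1}$. This functor is exact and takes $R_m$ to $\Lambda_m$ and $S$ to $\Z_p$. Let
$S\langle\lambda\rangle$ be the free $S$-module on a generator of weight $\lambda$. Its
weight $w$ part is $p^{\max(w-\lambda,0)}\Z_p$. Consequently
\begin{equation}
\label{eqn:weights}
\text{a map $S\langle\lambda\rangle\rightarrow S\langle\lambda'\rangle$ with
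$\lambda\geq\lambda'$ is multiplication by an element of $p^{\lambda-\lambda'}\Z_p$.}
\end{equation}

In the derived category of graded $R_v$-modules, to {\em attach a cell} of degree $t$ and
weight $\lambda$ to an object means to take the cone of a map to it from
$S\langle\lambda\rangle[t-1]$. Suppose that $\cM$ is built from $0$ by attaching finitely
many cells. Theorem \ref{theorem:lazard}(1) gives a finite graded free resolution of $S$
over $R_m$. Also, any map in the derived category between bounded complexes of graded free
$S$-modules is represented by a chain map. Taking iterated mapping cones, we obtain the
following.
\begin{itemize}
\item[(a)] $\RHom_{R_v}(S,\cM)$ is represented by a complex of graded free $S$-modules.
Each cell of degree $t$ and weight $\lambda$ contributes $\binom{\delta}{j}$ generators of
degree $t-j$ and weight $\lambda-jv$. Applying $|\cdot|$ gives
$\RHom_{\Lambda_v}(\Z_p,|\cM|)$.
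\item[(b)] $S\otimes^{\mathbf{L}}_{R_m}\cM$ is represented by a complex of graded free
$S$-modules. Each cell of degree $t$ and weight $\lambda$ contributes $\binom{\delta}{j}$
generators of degree $t+j$ and weight $\lambda+jm$. Applying $|\cdot|$ gives
$\Z_p\otimes^{\mathbf{L}}_{\Lambda_m}|\cM|$.
\end{itemize}
The weight $w$ part of the complex in (a) is a subcomplex of its image under $|\cdot|$,
and its cycles of degree $t-1$ represent maps $S\langle w\rangle[t-1]\rightarrow\cM$. This
gives a lifting criterion.
\begin{itemize}
\item[(c)] Suppose that all generators of degree $t-1$ in (a) have weight at least $w$,
and let $f:\Z_p[t-1]\rightarrow|\cM|$ be any map. Then $f$ lifts to a map
$S\langle w\rangle[t-1]\rightarrow\cM$, and $pf$ lifts to a map
$S\langle w+1\rangle[t-1]\rightarrow\cM$.
\end{itemize}

\begin{step}
We construct $X$ from a lift of $M$.
\end{step}

\noindent
Since $G(v)$ acts trivially on $\CH_i$, there are exact triangles
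$\tau_{>i}M\rightarrow\tau_{\geq i}M\rightarrow N(i)$, with the trivial action on $N(i)$.
So $M$ is built from shifts of $\Z_p$, one for each basis element of $N$. The order is
this: for $i=k,k-1,\ldots,0$, attach first all the cells of $N(i)$ of degree $i$, and then
all those of degree $i+1$.

Suppose that for some choice of weights the attaching maps can be lifted one after
another, giving $\cM$ with $|\cM|\simeq M$. The subquotient of $\cM$ formed by the cells
of $N(i)$ is the cone of a matrix over $S$ that lifts $\partial_N$. We form the complex in
(b) one such subquotient at a time and apply $|\cdot|$. The result is a filtered complex
$X$ with graded pieces $C(m)\otimes N(i)$.

Consider an entry of $d$ that lowers exterior degree by $s$, and goes from a cell of
degree $t$ in $N(i)$ to a cell of degree $t'$ in $N(i')$. Then $i'\geq i$ and $t'=t+s-1$.
If $i'>i$, then $t'\geq i+1\geq t$, so $s\geq1$. If $i'=i$, then the entry belongs to the
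differential of $C(m)\otimes N(i)$. Thus $s\geq0$ always, and
$d_0=\pm1\otimes\partial_N$.

\begin{step}
We construct a lift that proves (1).
\end{step}

\noindent
Give all the cells of $N(i)$ weight $3vi$. Suppose that we are about to attach a cell of
$N(i)$ of degree $t$. A generator of degree $t-1$ in (a) comes from an earlier cell, say
of degree $t'$ in $N(i')$, and has $j=t'-t+1$. If $i'=i$, then $j=0$. If $i'>i$, then
$j\leq i'-i+2\leq3(i'-i)$. In both cases its weight $3vi'-jv$ is at least $3vi$. By (c),
the attaching map lifts. In particular, $X$ exists for all $m\geq v$.

For an entry of $d_s$ as in Step 2 we have $i'\leq t'=t+s-1\leq i+s$. The weight therefore
drops by $sm-3v(i'-i)\geq s(m-3v)$, and (1) follows from \eqref{eqn:weights}.

\begin{step}
We construct a lift that proves (2).
\end{step}

\noindent
We first show that every attaching map of $M$ is divisible by $p$. For a complex $M'$, let
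$h(M')$ be the total dimension of the homology of
$\RHom_{\Lambda_1}(\Z_p,M')\otimes^{\mathbf{L}}\F_p$. Theorem \ref{theorem:lazard}(3)
gives $h(\Z_p)=2^{\delta}$. Attaching $c$ cells thus raises $h$ by at most $2^{\delta}c$,
and equality forces all $c$ attaching maps to vanish mod $p$. Since $N$ is minimal, the
homology of $M\otimes^{\mathbf{L}}\F_p$ has dimension $\operatorname{rank}(N)$. The
hypothesis of (2) then gives $h(M)=2^{\delta}\operatorname{rank}(N)$. So equality holds at
every stage, as claimed.

Now give each cell a weight equal to its degree. Since $v=1$, every generator of degree
$t-1$ in (a) has weight $t-1$. By the second part of (c), the attaching maps lift. For an
entry of $d_s$, the weight drops by $sm-(s-1)$. This is at least $m$ when $s\geq1$, so (2)
follows from \eqref{eqn:weights}.
\end{proof}

The same bookkeeping gives the following lemma, which we need in \S \ref{section:large}.

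\begin{lemma}
\label{lemma:restriction}
For odd $p$, the restriction map $\HH^j(G(1))\rightarrow\HH^j(G(m))$ takes values in
$p^{j(m-1)}\HH^j(G(m))$.
\end{lemma}
\begin{proof}
Represent $S\otimes^{\mathbf{L}}_{R_m}S\rightarrow S\otimes^{\mathbf{L}}_{R_1}S$ by a
chain map between the complexes in (b). In degree $j$ it goes from generators of weight
$jm$ to generators of weight $j$. By \eqref{eqn:weights} it is divisible by $p^{j(m-1)}$,
and the lemma follows on dualizing.
\end{proof}

\section{Proof of Theorem \ref{theorem:machine}}
\label{section:proof}

We split the complex $X$ using Gaussian elimination for chain complexes. This technique is
standard. The point is to do it over $\Z_p$ with pivots that are not units, while keeping
control of the divisibility of what is left.

\subsection{Cancellation}

\begin{lemma}
\label{lemma:cancel}
Let $X$ be a bounded complex of finitely generated free $\Z_p$-modules with a second
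grading, called exterior degree. Suppose that $d=d_a+d_{a+1}+\cdots$ for some $a\geq0$,
where $d_s$ lowers exterior degree by $s$ and is divisible by $p^{s\mu}$. Suppose that the
exponents of $d_a$ are at most $a\mu+e$, where $0\leq e\leq\mu$. Then $X=Q\oplus X'$ as
complexes filtered by exterior degree, and the following hold.
\begin{enumerate}
\item $\HH_*(Q)\cong\HH_*(X,d_a)_{\tor}$, and the spectral sequence of $Q\otimes\Q$
vanishes from page $a+1$ on.
\item Taking leading terms identifies $X'$ with $\HH_*(X,d_a)_{\fr}$. Its differential is
$d'_{a+1}+d'_{a+2}+\cdots$, where $d'_s$ lowers exterior degree by $s$ and is divisible by
$p^{s(\mu-e)}$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have $d_a^2=0$. Choose a bigraded decomposition $X=A\oplus B\oplus Z$, where $B$ is the
saturation of the image of $d_a$ and $B\oplus Z=\ker(d_a)$. Then
$\HH_*(X,d_a)_{\tor}=B/d_aA$ and $\HH_*(X,d_a)_{\fr}\cong Z$. The map
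$d_a:A\rightarrow B$ has a rational inverse $d_a^{-1}$, and $p^{a\mu+e}d_a^{-1}$ is
integral. Since $e\leq\mu$, the product of $d_a^{-1}$ with any $d_s$ with $s>a$, in either
order, is integral.

Write $\pr_Bd|_A=\phi=d_a+\psi$. The endomorphism $d_a^{-1}\psi$ of $A$ is integral, and
it is nilpotent since it lowers exterior degree. Hence $\phi A=d_aA$, and rationally
$$\phi^{-1}=d_a^{-1}-d_a^{-1}\psi d_a^{-1}+d_a^{-1}\psi d_a^{-1}\psi d_a^{-1}-\cdots.$$
It follows that $d\phi^{-1}:B\rightarrow X$ and $\phi^{-1}\pr_Bd:X\rightarrow A$ are
integral and do not raise exterior degree. Define subcomplexes
$$Q=A\oplus d\phi^{-1}(B)\qquad\text{and}\qquad X'=\{x\in X\mid\pr_Bx=\pr_Bdx=0\}.$$
Given $x\in X$, we can make $\pr_Bx$ vanish by subtracting a unique element of
$d\phi^{-1}(B)$, and then make $\pr_Bdx$ vanish by subtracting a unique element of $A$.
Thus $X=Q\oplus X'$, compatibly with the filtration. The complex $Q$ is isomorphic to
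$\phi:A\rightarrow B$, which proves (1).

The map $z\mapsto z-\phi^{-1}\pr_Bdz$ is an isomorphism $Z\rightarrow X'$ with inverse
$\pr_Z$. It turns the differential of $X'$ into $\pr_Z(d-d\phi^{-1}\pr_Bd)$. Now $d_aZ=0$
and $\pr_Zd_a=0$. Suppressing projections, this differential is therefore a sum of terms
$$\pm\,d_{s_1}d_a^{-1}d_{s_2}\cdots d_a^{-1}d_{s_t}\qquad(t\geq1,\ s_1,\ldots,s_t>a).$$
Such a term lowers exterior degree by $s=s_1+\cdots+s_t-(t-1)a\geq a+t$. Its valuation is
at least
$$(s_1+\cdots+s_t)\mu-(t-1)(a\mu+e)=s\mu-(t-1)e\geq s(\mu-e).$$
This proves (2).
\end{proof}

\subsection{The proof}

\begin{proof}[Proof of Theorem \ref{theorem:machine}]
Define
$$\mu_0=m-6,\qquad e_a=a(m-\mu_a)+\kappa,\qquad\mu_{a+1}=\mu_a-e_a.$$
The numbers $e_a$ and $m-\mu_a$ depend only on $a$ and $\kappa$. Choose $m_0$ so that
$e_a\leq\mu_a$ for $0\leq a\leq k+1$ whenever $m\geq m_0$. Let $X^0$ be the complex from
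Proposition \ref{proposition:complex}(1). We apply Lemma \ref{lemma:cancel} for
$a=0,\ldots,k+1$, with $(\mu,e)=(\mu_a,e_a)$, to split $X^a$ as $Q^a\oplus X^{a+1}$. At
each stage we must check that the exponents of $d_a$ are at most $a\mu_a+e_a=am+\kappa$.

\setcounter{step}{0}
\begin{step}
We remove the torsion of $\CH_*$.
\end{step}

\noindent
The exponents of $d_0=\pm1\otimes\partial_N$ are at most $\kappa$, so the lemma applies,
and
$$\HH_k(Q^0)\cong\bigoplus_{i+j=k}\ext^jL\otimes(\CH_i)_{\tor}.$$
Split $N(i)$ as the sum of $(\CH_i)_{\fr}$ and a resolution of $(\CH_i)_{\tor}$, and use
this to choose $A$, $B$ and $Z$ in the proof of the lemma. All the maps in that proof then
preserve the Postnikov filtration. On graded pieces, the inclusion $X^1\rightarrow X^0$ is
the inclusion of $C(m)\otimes(\CH_i)_{\fr}$ into $C(m)\otimes N(i)$, which is a rational
quasi-isomorphism. On $X^1$, the Postnikov index is total degree minus exterior degree.
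From its second page on, the spectral sequence of $X^1\otimes\Q$ for exterior degree is
therefore the spectral sequence $E$ of \S \ref{section:machine}.

We now discard the terms of $X^1$ of total degree greater than $k+1$. This does not change
$\HH_k$. It does not change the spectral sequence or its lattices in total degrees at most
$k$. In total degree $k+1$ it replaces each lattice by one that surjects onto it, and the
differential factors through this surjection. So no exponents change.

\begin{step}
We cancel $d_1$.
\end{step}

\noindent
The map $d_1$ on $X^1$ is the differential of $C(m)\otimes(\CH_*)_{\fr}$. By Theorem
\ref{theorem:lazard}(2), the complex $C(m)$ has the same ranks and homology as the
Chevalley--Eilenberg complex of $p^mL$. The exponents of $d_1$ are thus the numbers $m+b$,
where $b$ is an exponent of $d^1$. The lemma applies, and
$\HH_k(Q^1)\cong\bigoplus_{b\in\cB_1}\Z/p^{m+b}$. Using Theorem \ref{theorem:lazard}(2)
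again, the lattice in $E^2_{ji}$ defined by $X^2$ is
$$\HH_j(G(m))_{\fr}\otimes(\CH_i)_{\fr}=p^{mj}\cE^2_{ji}.$$

\begin{step}
We cancel the higher differentials.
\end{step}

\noindent
Let $a\geq2$, and suppose that $X^a$ defines the lattice $p^{mj}\cE^a_{ji}$ in $E^a_{ji}$.
The leading term $d_a$ of its differential is $d^a$, which lowers $j$ by $a$. With respect
to these rescaled lattices, the exponents of $d^a$ are increased by $am$. The lemma
applies, and $\HH_k(Q^a)\cong\bigoplus_{b\in\cB_a}\Z/p^{am+b}$. By part (2) of the lemma,
$X^{a+1}$ defines the lattice $p^{mj}\cE^{a+1}_{ji}$, so the induction continues.

Finally, $d_s$ raises the Postnikov index by $s-1$, and this index lies between $0$ and
$k$. Hence $X^{k+2}$ has zero differential, and $\HH_k(X^{k+2})\cong\Z_p^{\gamma}$. Adding
up the summands gives the theorem.
\end{proof}

\section{Large primes}
\label{section:large}

In this section we prove Theorem \ref{maintheorem:large}. We use the notation of
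\S \ref{section:deep}, with $v=1$ and $q=p^m$. Choose $P_k$ so that the following hold for
$p\geq P_k$.
\begin{itemize}
\item We have $p>2k+4$, and $K_i(\Z)$ has no $p$-torsion for $i\leq k+2$.
\item For $j\leq k+3$ and large $n$, the module $\HH^j(\fsl_n(\Z_p))$ is free on the
monomials in the $\omega_r$.
\end{itemize}
The first condition excludes only finitely many primes since the $K_i(\Z)$ are finitely
generated. The same is true of the second by Lemma \ref{lemma:lie}. It implies that the
monomials in the $\omega_r$ form a basis of $\HH^j(\fsl_n(\F_p);\F_p)$ for $j\leq k+2$.
With Theorem \ref{theorem:lazard}(2), it also implies that
\begin{equation}
\label{eqn:killed}
\text{the torsion in $\HH^j(G(m))$ and in $\HH_j(G(m))$ is killed by $q$ for $j\leq k+2$.}
\end{equation}

\subsection{The regulator classes}

In this section, $r$ ranges over the integers with $3\leq2r-1\leq k+2$. We use the
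following known facts.
\begin{itemize}
\item[(K1)] For $2\leq i\leq k+2$, the group $K_i(\Z_p;\Z_p)$ vanishes if $i$ is even. The
Chern class is an isomorphism $K_{2r-1}(\Z_p;\Z_p)\cong\HH^1(\Q_p;\Z_p(r))\cong\Z_p$
\cite{HesselholtMadsen}.
\item[(K2)] For odd $r$, the image of $K_{2r-1}(\Z)\otimes\Z_p\cong\Z_p$ in this group is
generated by $\zeta_p(r)$. This follows from \cite{Soule} and the main conjecture of
Iwasawa theory, since $K_{2r-2}(\Z)\otimes\Z_p=0$; see also
\cite{Calegari,RandalWilliams}.
\item[(K3)] The Bloch--Kato exponential $\exp:\Q_p\rightarrow\HH^1(\Q_p;\Q_p(r))$ is an
isomorphism and takes $p^r\Z_p$ onto $\HH^1(\Q_p;\Z_p(r))$ \cite[Theorem 4.2]{BlochKato}.
\item[(K4)] The Chern class of $u\in K_{2r-1}(\Z_p)$ is $\exp(\epsilon\,\omega_r(u))$,
where $\epsilon=((r-1)!)^2/(2r-1)!$ \cite[Theorem 1.3.2]{HuberKings}. For us $\epsilon$ is
a $p$-adic unit.
\item[(K5)] There is some $u\in K_{2r-1}(\Z_p)$ with $\omega_r(u)\neq0$.
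\end{itemize}
To see (K5), let $\eta\neq1$ be a $(p-1)^{\text{st}}$ root of unity in $\Z_p$. The
regulator of the associated cyclotomic element is a nonzero multiple of the $p$-adic
polylogarithm $\mathrm{Li}_r(\eta)$ \cite{BesserDeJeu,HuberKings}, and by \cite{Coleman}
$$(1-p^{-r})\,\mathrm{Li}_r(\eta)\equiv(1-\eta)^{-1}\sum_{a=1}^{p-1}\eta^a/a^r\pmod p.$$
The polynomial $\sum_{a=1}^{p-1}x^a/a^r$ over $\F_p$ has degree $p-1$ and vanishes at $0$
and $1$, so it is nonzero at some $\eta$.

A $p$-complete spectrum has no nonzero $k$-invariants in a range of length less than
$2p-2$. Hence the $(k+2)^{\text{nd}}$ Postnikov stages of $\cS(\Z_p)$ and $\cS(\Z)$ are
the infinite loop spaces
$$\Pi=\prod_rK(\Z_p,2r-1)\qquad\text{and}\qquad\Pi'=\prod_{r\text{ odd}}K(\Z_p,2r-1).$$
There are no stable operations between different factors in this range. By (K2), the map
$\Pi'\rightarrow\Pi$ is thus multiplication by $\zeta_p(r)$ on the $r^{\text{th}}$ factor.
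Let $\beta_r\in\HH^{2r-1}(\SL_n(\Z_p))$ be the pullback of the $r^{\text{th}}$ fundamental
class of $\Pi$.

\begin{proposition}
\label{proposition:regulator}
For $n\gg0$ and $m\geq1$, the restriction of $\beta_r$ to $G(m)$ equals $c_rx_r$, where
$c_r=q^{2r-1}/p^r$ and $x_r\in\HH^{2r-1}(G(m))$ is a class whose rationalization is a unit
multiple of $q^{-(2r-1)}\omega_r$.
\end{proposition}

\begin{remark}
In particular, $\beta_r$ vanishes mod $p$ on $G(1)$. A vanishing result of this kind
underlies the theorem of Randal-Williams \cite{RandalWilliams}, who uses functor homology.
\end{remark}

\begin{proof}
\setcounter{step}{0}
Set $j=2r-1$.

\begin{step}
Rationally, $\beta_r$ is a unit multiple of $p^{-r}\omega_r$.
\end{step}

\noindent
The class $\beta_r$ comes from a primitive class on $\cS(\Z_p)$, so it is rationally a
multiple of $\omega_r$. Take $u$ as in (K5). By (K1), (K3) and (K4), the number
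$\beta_r(u)$ is a unit times $p^{-r}\omega_r(u)$. This determines the multiple.

Theorem \ref{theorem:lazard}(2) now gives a class $x_r$ as in the statement such that
$\beta_r-c_rx_r$ is torsion on $G(m)$. We must show that this torsion class is zero.

\begin{step}
The restriction of $\beta_r$ to $G(1)$ is divisible by $p$.
\end{step}

\noindent
We may increase $n$, so assume that $p\nmid n$. By Theorem \ref{theorem:lazard}(3), the
reduction of $\beta_r$ mod $p$ is an alternating $j$-form $f$ on $\fsl_n(\F_p)$. For $m=1$
we have $c_r=p^{r-1}$, so $f$ is the reduction of a torsion class. By \eqref{eqn:killed}
this class is killed by $p$. Hence $f$ is a Bockstein, which means that it is an exact
form.

Since $\beta_r$ extends to $\SL_n(\Z_p)$, the form $f$ is invariant under $\SL_n(\F_p)$.
Its translate by an elementary matrix with entry $t$ is a polynomial in $t$ of degree at
most $2j<p$. This polynomial is constant on $\F_p$, and hence constant. So $f$ is
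invariant under the algebraic group $\SL_n$, and since $p\nmid n$ it extends to a
$\GL_n$-invariant form on $\mathfrak{gl}_n$. By the first fundamental theorem of invariant
theory \cite{DeConciniProcesi}, it is a linear combination of products of traces.
Antisymmetrizing, which is possible since $j<p$, we see that $f$ is a polynomial in the
$\omega_s$. No nonzero such polynomial is exact, so $f=0$.

\begin{step}
The torsion class vanishes.
\end{step}

\noindent
By Step 2 and Lemma \ref{lemma:restriction}, the restriction of $\beta_r$ to $G(m)$ lies
in $q\HH^j(G(m))$. So does $c_rx_r$, since $r\geq2$. By \eqref{eqn:killed}, the module
$q\HH^j(G(m))$ is torsion-free. Hence $\beta_r=c_rx_r$.
\end{proof}

\subsection{The proof of Theorem \ref{maintheorem:large}}

Let $c:\Pi\rightarrow\Pi$ be multiplication by $c_r$ on the $r^{\text{th}}$ factor, and
let $x:BG(m)\rightarrow\Pi$ classify the $x_r$. Proposition \ref{proposition:regulator}
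says that the map $BG(m)\rightarrow\Pi$ coming from \eqref{eqn:square} is homotopic to
$c\circ x$. Let $W\rightarrow\Pi$ be the pullback of $\Pi'\rightarrow\Pi$ along $c$, and
let $Y'$ be its fiber. We obtain a commutative square
\begin{equation}
\label{eqn:model}
\begin{CD}
B\Gamma(m) @>>> W\\
@VVV @VVV\\
BG(m) @>{x}>> \Pi.
\end{CD}
\end{equation}
The map $Y\rightarrow Y'$ is an isomorphism on $\pi_i$ for $i\leq k+1$ and is onto on
$\pi_{k+2}$. By Theorem \ref{theorem:calegari}, for $n\gg0$ the square \eqref{eqn:model}
induces
\begin{equation}
\label{eqn:fiber}
\CH_i\cong\HH_i(Y')\qquad(i\leq k+1).
\end{equation}
Lazard's isomorphism is multiplicative. By Theorem \ref{theorem:lazard}(2) and the choice
of $P_k$, the monomials in the $x_r$ therefore form a basis of $\HH^j(G(m))_{\fr}$ for
$j\leq k+1$. In this range $\HH^*(\Pi)$ is the exterior algebra on its fundamental
classes, so $x$ induces
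\begin{equation}
\label{eqn:base}
\HH_j(G(m))_{\fr}\cong\HH_j(\Pi)\qquad(j\leq k+1).
\end{equation}

\begin{proof}[Proof of Theorem \ref{maintheorem:large}]
We will split the small chain complex into two pieces, one for each term in the theorem.

\begin{claim}
In degrees at most $k$, the complexes $\cY$ and $\cW$ compute the homology of $Y'$ and
$W$. For $i\leq k+1$, the map $\HH^i(W;\F_p)\rightarrow\HH^i(Y';\F_p)$ is onto.
\end{claim}
\begin{proof}[Proof of claim]
Let $F_r(a)$ be the fiber of multiplication by $a$ on $K(\Z_p,2r-1)$. Both $Y'$ and $W$
are products over $r$. For even $r$, their factors are $K(\Z_p,2r-2)$ and $F_r(c_r)$. For
odd $r$, they are $F_r(\zeta_p(r))$ and $F_r(\gcd(c_r,\zeta_p(r)))\times K(\Z_p,2r-1)$. In
degrees less than $2p$, the Pontryagin ring of $K(\Z_p,2r-2)$ is polynomial and that of
$K(\Z_p,2r-1)$ is exterior. The Serre spectral sequence then shows that $\cK_r(a)$
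computes the homology of $F_r(a)$ in degrees at most $k+2$. A factor with $2r-2>k$ does
not affect degrees at most $k$, so the first statement follows from the K\"unneth formula.

Since $p$ divides every $c_r$, this description shows that $W$ and $Y'\times\Pi$ have the
same mod $p$ Betti numbers in degrees at most $k+1$. So all classes of these degrees
survive in the mod $p$ Serre spectral sequence of $W\rightarrow\Pi$, which gives the
second statement.
\end{proof}

\begin{claim}
The hypothesis of Proposition \ref{proposition:complex}(2) holds.
\end{claim}
\begin{proof}[Proof of claim]
A class in $\HH^i(\Gamma(1);\F_p)$ is a map $\CC\otimes\F_p\rightarrow\F_p[i]$ of
complexes of $\Lambda_1$-modules. Apply Claim 1 and \eqref{eqn:fiber} with $m=1$. For
$i\leq k+1$, every linear functional on $\HH_i(\CC\otimes\F_p)$ comes from such a map.
Hence $\tau_{\leq k+1}(\CC\otimes\F_p)$ is a direct sum of shifts of $\F_p$. The homology
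of $M\otimes^{\mathbf{L}}\F_p$ vanishes above degree $k+1$, and the natural map
$\tau_{\leq k+1}(\CC\otimes\F_p)\rightarrow M\otimes^{\mathbf{L}}\F_p$ is onto on
homology. Its restriction to a suitable sum of shifts of $\F_p$ is therefore a
quasi-isomorphism.
\end{proof}

Let $X$ be the complex from Proposition \ref{proposition:complex}(2), and write
$d=d_0+qD$. Since $d^2=d_0^2=0$, we have
\begin{equation}
\label{eqn:commute}
dD=-Dd_0\qquad\text{and}\qquad Dd=-d_0D.
\end{equation}
The differential of $C(m)$ has the form $q\partial$. By \eqref{eqn:killed}, the image
$B_j$ of $\partial$ in degree $j$ is a direct summand for $j\leq k+1$. Let $A_{j+1}$ be a
complement to the kernel of $\partial$ in degree $j+1$, and let $A$ and $B$ be the sums of
the $A_{j+1}$ and the $B_j$ over $j\leq k+1$. We can then write
$$C(m)=(A\oplus B)\oplus Z$$
as complexes, where $\partial:A\rightarrow B$ is an isomorphism and $\HH_j(Z)$ maps
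isomorphically to $\HH_j(G(m))_{\fr}$ for $j\leq k+1$. The latter has rank $h_j$, so
counting ranks shows that $B_j$ has rank $\rho_j(n)$.

Let $\pr_B$ be the projection of $X$ onto $B\otimes N$. It commutes with $d_0$. Define
$$Q=(A\otimes N)+D(A\otimes N)\qquad\text{and}\qquad X'=\{y\in X\mid\pr_By=\pr_BDy=0\}.$$

\begin{claim}
We have $X=Q\oplus X'$ as complexes with their Postnikov filtrations. The graded pieces of
$X'$ are the $Z\otimes N(i)$, and
$\HH_k(Q)\cong\bigoplus_{j=1}^k\HH_{k-j}(\cY\otimes\Z/q)^{\rho_j(n)}$.
\end{claim}
\begin{proof}[Proof of claim]
By \eqref{eqn:commute}, both $Q$ and $X'$ are subcomplexes. The map
$\pr_BD:A\otimes N\rightarrow B\otimes N$ preserves the Postnikov filtration and induces
$\partial\otimes1$ on graded pieces, so it is a filtered isomorphism. Given $y\in X$, we
can thus make $\pr_By$ vanish by subtracting a unique element of $D(A\otimes N)$, and then
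make $\pr_BDy$ vanish by subtracting a unique element of $A\otimes N$. This gives the
filtered splitting. On graded pieces it is the splitting of $C(m)$ tensored with $N(i)$.

For $y\in A\otimes N$ we have $dy=d_0y+qDy$ and $dDy=-Dd_0y$. So $Q$ is the mapping cone
of multiplication by $q$ on $(B\otimes N,d_0)$, and
$\HH_k(Q)\cong\bigoplus_jB_j\otimes\HH_{k-j}(N\otimes\Z/q)$. By \eqref{eqn:fiber} and
Claim 1, the complexes $N$ and $\cY$ have the same homology in degrees at most $k$. The
universal coefficient theorem finishes the proof.
\end{proof}

\begin{claim}
$\HH_k(X')\cong\HH_k(\cW)$.
\end{claim}
\begin{proof}[Proof of claim]
The chains on $W$ are the chains on $\Pi$ with coefficients in the chain complexes of the
fibers. Truncate these coefficients above degree $k$, and filter by their truncations. We
obtain a filtered complex $X_W$ with $\HH_k(X_W)\cong\HH_k(W)$, whose graded pieces are
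$C_*(\Pi)\otimes^{\mathbf{L}}\HH_i(Y')[i]$ for $0\leq i\leq k$. The same construction for
$B\Gamma(m)\rightarrow BG(m)$ gives $X$, so \eqref{eqn:model} induces a filtered map
$X'\subset X\rightarrow X_W$.

By Claim 3 and \eqref{eqn:fiber}, on graded pieces this is the map
$Z\subset C(m)\rightarrow C_*(\Pi)$ tensored with $N(i)$. By \eqref{eqn:base}, the cone of
$Z\rightarrow C_*(\Pi)$ has no homology in degrees at most $k+1$. The same is then true of
the cone of $X'\rightarrow X_W$. Hence $\HH_k(X')\cong\HH_k(W)$, and Claim 1 applies.
\end{proof}

\noindent
Since $\HH_k(\SL_n(\Z,q))\cong\HH_k(X)\cong\HH_k(X')\oplus\HH_k(Q)$, Claims 3 and 4 prove
the theorem.
\end{proof}

\end{document}
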